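\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sss}{\mathsf{s}}
\newcommand{\YY}{\mathsf{Y}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EY}{\mathscr{E}^{\mathsf{Y}}}
\newcommand{\dY}{\mathscr{D}^{\mathsf{Y}}}
\newcommand{\EXY}{\mathscr{E}^{X\mathsf{Y}}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\mug}{\mu_{\mathrm{Gin}}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\db}{\bar\partial}
\newcommand{\As}[1]{\textup{(\textbf{#1})}}

\begin{document}
\title[The environment of a tagged Ginibre particle]{The environment of a tagged particle in the Ginibre interacting Brownian motion has spectral gap two}
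\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the configuration seen from a tagged particle of the Ginibre interacting Brownian motion relaxes exponentially fast, and that its spectral gap is exactly two. For the infinite planar Coulomb gases of intensity $1/\pi$ obtained from the sphere, the gap is at least $\beta$ at every inverse temperature $0<\beta\le2$. As a result, the velocity autocorrelation has no long-time tail, and the central limit theorem for the tagged particle holds with error $O(1/t)$. A tagged particle pulled by a force $|F|<\sqrt\beta$ has a steady state equivalent to the equilibrium one, and its velocity is analytic in $F$ and obeys the Einstein relation. The self-diffusion constant is at least half that of a free particle, so Osada's sub-diffusivity theorem does not hold. The rigidity of the Coulomb gas suppresses the memory of a tagged particle rather than its motion.
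\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:1}

We study infinitely many Brownian particles $(X^i)_{i\in\mathbb N}$ in $\R^2$ that repel each other through the Coulomb potential $-\log|x|$. At inverse temperature $\beta$, they are governed by the infinite-dimensional stochastic differential equation (ISDE)
\begin{equation}\label{:ISDE}
X^i_t-X^i_0=B^i_t+\frac\beta2\int_0^t\lim_{R\to\infty}\sum_{j\ne i,\ |X^i_u-X^j_u|<R}\frac{X^i_u-X^j_u}{|X^i_u-X^j_u|^2}\,du ,
\end{equation}
where the $B^i$ are independent Brownian motions. We tag one particle, say $X=X^1$. It is not a Markov process, but the environment seen from it,
\[
\YY_t=\sum_{j\ne1}\delta_{X^j_t-X^1_t},
\]
is a reversible diffusion, and $X$ is an additive functional of $\YY$. Thus the long-time behavior of $X$ is decided by the rate at which $\YY$ forgets its past.

The theory of Kipnis and Varadhan \cite{KV,DFGW} derives an invariance principle from the ergodicity of $\YY$ alone. For potentials of Ruelle class with a convex hard core, the limit is non-degenerate in dimensions $d\ge2$ \cite{O98}. Finer questions need a rate. These include the speed of convergence, the decay of the velocity autocorrelation, and the steady state of a particle pulled by a force. For short-range forces the rate is poor because particles are conserved. Already for independent particles, a density fluctuation of size $R$ survives for a time $R^2$, and $\YY$ has no spectral gap. The velocity autocorrelation of a short-range system is predicted to have a long-time tail of order $t^{-d/2-1}$ \cite{HHK}. The Einstein relation was proved in a weak form for simple exclusion in $d\ge3$ \cite{LR,Lo}. Perturbative constructions of steady states \cite{KO,ABF} assume a gap, and concern tracers that do not act on their environment.

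The Coulomb gas is far more rigid than a short-range gas, and Osada \cite{O25} asked how this rigidity shows itself in the motion of a tagged particle. His answer for $\beta=2$ was that the particle is sub-diffusive. The same was conjectured for all $\beta>0$ in \cite{OO}. We give a different answer: the environment process has a spectral gap.

We identify $\R^2$ with $\C$. For $\beta=2$, the equilibrium state is the Ginibre random point field $\mug$, which is determinantal with kernel
\[
\mathsf K(x,y)=\pi^{-1}e^{x\bar y-|x|^2/2-|y|^2/2}.
\]
The corresponding solution of \eqref{:ISDE} is the Ginibre interacting Brownian motion \cite{O12,OT}.

Let $\mathsf S$ be the space of locally finite configurations $\sss=\sum_j\delta_{s_j}$ with the vague topology, and let $\vartheta_x\sss=\sum_j\delta_{s_j-x}$. A function $f$ on $\mathsf S$ is local if it depends only on the points in some compact set. A local function is smooth if $f(\delta_{s_1}+\dots+\delta_{s_m})$ is smooth for each $m$. For local smooth $f$ and $g$, we set
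\[
\DD[f,g]=\frac12\sum_j\nabla_jf\cdot\nabla_jg,\qquad Df=-\sum_j\nabla_jf .
\]
Thus $Df(\sss)$ is the gradient of $f(\vartheta_x\sss)$ at $x=0$. If $\mu$ is the equilibrium state and $\mu_0$ is its reduced Palm measure at the origin, then $\YY$ has the Dirichlet form \cite{O10}
\begin{equation}\label{:EY}
\EY(f,g)=\int_{\mathsf S}\Big\{\frac12Df\cdot Dg+\DD[f,g]\Big\}\,d\mu_0 .
\end{equation}
Its domain $\dY$ is the closure of the local smooth functions of finite energy in $L^2(\mu_0)$. We write $L$ for the generator and $T_t=e^{tL}$. Unless stated otherwise, $\|\cdot\|$, $(\cdot,\cdot)$, and $\Var$ refer to $\mu_0$.

\begin{theorem}\label{t:1}
For the Ginibre interacting Brownian motion,
\[
\inf\Big\{\frac{\EY(f,f)}{\Var(f)}\,;\ f\in\dY,\ \Var(f)>0\Big\}=2 .
\]
\end{theorem}

Suzuki \cite{Su} recently proved that the unlabeled process $\sum_i\delta_{X^i_t}$ has spectral gap two. That result does not see the tag, and it gives no information on where a given particle goes. Theorem \ref{t:1} says that following one particle creates no slower mode. We know of no other infinite system of locally conserved Brownian particles whose environment process has been shown to have a gap.

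We deduce Theorem \ref{t:1} and its consequences from general theorems. Let $\CC$ be the algebra of local smooth $f$ such that $f$ and $\sup_j|\nabla_jf|$ are bounded. Given $\beta>0$, we consider the following conditions on a random point field $\mu$.

\smallskip\noindent
\As{A1} $\mu$ is invariant under the isometries of $\R^2$, has intensity $1/\pi$ and bounded correlation functions of each order, and does not charge the empty configuration.

\smallskip\noindent
\As{A2} There exists $b=(b_1,b_2)$ such that $\|b_p\|^2\le\beta/4$ for $p=1,2$ and
\[
\int Df\,d\mu_0=-2\int bf\,d\mu_0\quad\text{for all }f\in\CC .
\]

\noindent
\As{A3} $\beta\Var(f)\le2\int\DD[f,f]\,d\mu_0$ for all $f\in\CC$.

\smallskip\noindent
\As{A4} $\beta\Var(f)\le\EY(f,f)$ for all $f\in\CC$.

\smallskip
Our examples come from the Coulomb gas on the sphere. For $n\ge2$, let $\mu^n$ be the law of $n$ points in $\C$ with density proportional to
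\begin{equation}\label{:sphere}
\prod_{i<j}|s_i-s_j|^\beta\prod_j\Big(1+\frac{|s_j|^2}n\Big)^{-a},\qquad a=\frac{\beta(n-1)}2+2 .
\end{equation}
Throughout, $\chi$ is a smooth radial function such that $0\le\chi\le1$, $\chi=1$ on $\{|s|\le1\}$, and $\chi=0$ on $\{|s|\ge2\}$.

\begin{theorem}\label{t:2}
Let $0<\beta\le2$. Then $\{\mu^n\}$ is tight, and every limit point $\mu$ satisfies \As{A1}--\As{A4} with
\begin{equation}\label{:b}
b(\sss)=-\frac\beta2\lim_{R\to\infty}\sum_j\chi\Big(\frac{s_j}R\Big)\frac{s_j}{|s_j|^2}\quad\text{in }L^2(\mu_0).
\end{equation}
For $\beta=2$, the only limit point is $\mug$.
\end{theorem}

The constant $\beta$ in \As{A4} is the Debye relaxation rate, that is, the decay rate of long density waves in the linearized mean-field equation.

Under \As{A1} and \As{A2}, the form $\int\DD[f,f]\,d\mu$ defines a $\mu$-reversible interacting Brownian motion (Section \ref{s:4}). Each tagged particle satisfies
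\begin{equation}\label{:X}
X_t-X_0=B_t+\int_0^tb(\YY_u)\,du
\end{equation}
with a standard Brownian motion $B$. For the fields of Theorem \ref{t:2}, this is \eqref{:ISDE} with a smooth cut-off. Let $P_\sss$ be the law of $(X,\YY)$ started at $(0,\sss)$, and let $P=\int P_\sss\,\mu_0(d\sss)$. We write $X_t=(X_{1,t},X_{2,t})$.

\begin{theorem}\label{t:3}
Assume \As{A1}--\As{A4}. Then the following hold.

\noindent\textup{(1)} $\|T_tf-\int f\,d\mu_0\|\le e^{-\beta t}\|f\|$ for all $f\in L^2(\mu_0)$.

\noindent\textup{(2)} The velocity autocorrelation $\frac12\frac{d^2}{dt^2}E[X_{1,t}^2]$ equals $-C(t)$, where
\[
0\le C(t)=(b_1,T_tb_1)\le\frac\beta4e^{-\beta t}.
\]
The constant $\sigma^2=1-2\int_0^\infty C(t)\,dt$ satisfies $\frac12\le\sigma^2\le1$, and
\[
\sigma^2t\le E[X_{1,t}^2]\le\sigma^2t+\frac1{2\beta}\quad\text{for all }t\ge0 .
\]

\noindent\textup{(3)} For $\mu$-a.e.\ initial configuration and every particle $i$, the process $\epsilon X^i_{\cdot/\epsilon^2}$ converges in law in $C([0,\infty);\R^2)$ to $\sigma B$ as $\epsilon\to0$.
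\end{theorem}

\begin{remark}\label{r:1}
For $\beta=2$, Theorem \ref{t:3}(3) contradicts the main theorem of \cite{O25}, and hence the two-dimensional conjecture in \cite{OO}. The conflict is easy to see. From \As{A2} and \As{A3},
\begin{equation}\label{:key}
\Big|\int e\cdot Df\,d\mu_0\Big|^2\le\beta\Var(f)\le2\int\DD[f,f]\,d\mu_0\quad\text{for unit vectors }e .
\end{equation}
The proof in \cite{O25} rests on functions $f_k$ such that $D_1f_k\to1$ and $\int\DD[f_k,f_k]\,d\mu_0\to0$, and \eqref{:key} excludes them. In the arXiv version of \cite{O25}, the translation derivative in Lemma 6.1 is computed as if the conditional measure $\mu_0(\cdot\,|\,\mathcal G_\infty)$ were covariant under translations. Lemma 5.9 there gives covariance only when the base point of the Palm measure moves as well.
\end{remark}

We next apply a constant force $F\in\R^2$ to the tagged particle. Let $P^F_\sss$ have density $Z_t=\exp(F\cdot B_t-|F|^2t/2)$ with respect to $P_\sss$ up to time $t$. In \eqref{:ISDE}, this adds $Ft$ to the equation of the tagged particle and leaves the other equations unchanged. We set $P^F=\int P^F_\sss\,\mu_0(d\sss)$ and $\gamma_F=\beta-\sqrt\beta\,|F|$.

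\begin{theorem}\label{t:4}
Assume \As{A1}--\As{A4}. Then the following hold.

\noindent\textup{(1)} Let $|F|<\sqrt\beta$. The driven environment process has a unique invariant probability measure $h_F\mu_0$ that is absolutely continuous with respect to $\mu_0$. Moreover, $h_F\in\dY$ and $h_F>0$ a.e. If $\YY_0$ has density $g\in L^2(\mu_0)$, then the density $g_t$ of $\YY_t$ satisfies
\[
\|g_t-h_F\|\le e^{-\gamma_Ft}\|g-h_F\| .
\]

\noindent\textup{(2)} Let $|F|<\sqrt\beta$. Then $X_t/t\to v(F)$ $P^F$-a.s.\ for a non-random $v(F)$. The function $v$ is real analytic on $\{|F|<\sqrt\beta\}$ and satisfies the Einstein relation
\[
v(F)=\sigma^2F+O(|F|^3).
\]

\noindent\textup{(3)} For every $F\in\R^2$,
\[
\liminf_{t\to\infty}\frac{F\cdot X_t}t\ge\frac{\beta|F|^2}{4\beta+2|F|^2}\quad P^F\text{-a.s.}
\]
\end{theorem}

\begin{theorem}\label{t:5}
Assume \As{A1}--\As{A4}. Then the following hold.

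\noindent\textup{(1)} Let $|F|<\sqrt\beta$ and $0<\delta<\gamma_F$. There exist holomorphic functions $\Lambda_F$ and $c_F$ on a neighborhood of $0\in\C^2$, with $\Lambda_F(0)=0$ and $c_F(0)=1$, such that
\[
E^F[e^{\theta\cdot X_t}]=c_F(\theta)e^{t\Lambda_F(\theta)}+O(e^{-\delta t})
\]
uniformly in this neighborhood. In particular, each cumulant of $X_t$ is an affine function of $t$ up to an exponentially small error.

\noindent\textup{(2)} Let $\Phi$ be the standard normal distribution function. There exists $c<\infty$ such that
\[
\sup_{x\in\R}\big|P(X_{1,t}\le x\sigma\sqrt t)-\Phi(x)\big|\le c/t\quad\text{for }t\ge1 .
\]
\end{theorem}

\begin{remark}
We prove that the rate $\beta$ is optimal only for $\beta=2$. For $|F|\ge\sqrt\beta$, we obtain ballistic motion but no steady state. We do not treat $\beta>2$. For $\beta<2$, we do not compare the limits of \eqref{:sphere} with the fields constructed from planar ensembles in \cite{OO}.
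\end{remark}

We now describe the idea of the proof. Suzuki \cite{Su} and Chafa\"i \cite{Ch} proved the Poincar\'e inequality for symmetric functions of the Ginibre ensemble as follows. They multiply $f$ by the Vandermonde determinant and use a $\db$-estimate to approximate $f$ by a holomorphic function. They then observe that a real function of mean zero cannot be close to a holomorphic one. Related inequalities at other temperatures appear in \cite{BM,R}, and recent work on the fluid phase is in \cite{BL}. Berman \cite{Be} had earlier exploited plurisubharmonicity for $\beta\le2$. Lemma \ref{l:21} below is a form of this known argument.

A tag breaks the symmetry. The approximating function then has poles where the tagged particle meets the others, and the second step fails as it stands. We deal with the poles in two ways. First, on the sphere we put the tagged particle at infinity, so that the poles become polynomial growth. This gives \As{A3}, which is half of the sharp rate. Second, we let the tagged particle move, and apply the $\db$-estimate to all particles at once. Holomorphy in the tagged coordinate forces the coefficient of a $k$-fold pole to be $n^{-k}$ times a $k$th derivative of the regular part. Hence the poles are invisible to test functions that vary slowly with the position of the tagged particle. This gives \As{A4}.

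Once these inequalities are available, we use the martingale method of Gordin and Lif\v sic \cite{GL} and the spectral method of Nagaev \cite{Na}. The treatment of the force follows the spirit of \cite{KO,ABF}.

The paper is arranged as follows. Section \ref{s:2} contains estimates on the sphere that are uniform in $n$. In Section \ref{s:3}, we pass to the limit and prove Theorem \ref{t:2}. In Section \ref{s:4}, we describe the tagged particle process and its twisted semigroups. Section \ref{s:5} completes the proofs of the main theorems. Section \ref{s:6} is an appendix on Dirichlet forms. The letter $c$ denotes positive constants that may change from line to line.

\section{The Coulomb gas on the sphere}\label{s:2}

In Section \ref{s:2}, we fix $0<\beta\le2$ and study $\mu^n$. Let
\[
\lambda_n(ds)=(1+|s|^2/n)^{-2}ds
\]
be the area measure of the sphere of area $\pi n$ in stereographic coordinates. The density of $\mu^n$ with respect to $\lambda_n^{\otimes n}$ is a constant times the product of the $\beta$th powers of the chordal distances. Hence $\mu^n$ is invariant under the isometries of the sphere. These include the linear isometries of $\R^2$ and the maps
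\begin{equation}\label{:rot}
\mathcal R^n_x(s)=\frac{s+x}{1-\bar xs/n},\qquad x\in\C .
\end{equation}
In particular, the intensity measure of $\mu^n$ is $\lambda_n/\pi$.

Let $N=n-1$. The reduced Palm measure $\mu^n_0$ is the law of $N$ points whose density is proportional to \eqref{:sphere} times $\prod_j|s_j|^\beta$, with the same value of $a$. We write $\Delta(z)=\prod_{i<j}(z_i-z_j)$ and
\[
\Gamma_n(f)=\sum_j(1+|s_j|^2/n)^2|\nabla_jf|^2 .
\]

\subsection{The $\db$-estimate}

We use H\"ormander's theorem in the following form; see \cite{Ho} and \cite[Chapter VIII, Theorem 6.1]{De}. Let $\varphi$ be smooth on $\C^k$, and suppose that its complex Hessian dominates a diagonal matrix with positive continuous entries $\omega_j$. Let $g=\sum_jg_j\,d\bar z_j$ be $\db$-closed. Then $\db u=g$ has a solution such that
\[
\int|u|^2e^{-\varphi}dz\le\int\sum_j\omega_j^{-1}|g_j|^2e^{-\varphi}dz ,
\]
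provided that the right-hand side is finite.

\begin{lemma}\label{l:21}
Let $m(dz)=Z^{-1}|\Delta(z)|^\beta\prod_j(1+|z_j|^2)^{-a}dz$ be a probability measure on $\C^k$. Let $G$ be a bounded, smooth, real function that is symmetric in the variables $z_j$, $j\in J$. Then there exists a function $h$, symmetric in the same variables, such that $h\prod_{i<j,\ \{i,j\}\not\subset J}(z_i-z_j)$ is entire and
\begin{equation}\label{:21}
\int|G-h|^2dm\le\frac1{4a}\int\sum_j(1+|z_j|^2)^2|\nabla_jG|^2dm .
\end{equation}
\end{lemma}

\begin{proof}
Let $I$ be the right-hand side, which we may assume finite. Set
\[
\varphi_\epsilon=a\sum_j\log(1+|z_j|^2)+\Big(1-\frac\beta2\Big)\log(|\Delta|^2+\epsilon).
\]
Because $\beta\le2$, the last term is plurisubharmonic for $\epsilon>0$. We can thus take $\omega_j=a(1+|z_j|^2)^{-2}$. Note that $e^{-\varphi_\epsilon}\uparrow e^{-\varphi_0}$ as $\epsilon\downarrow0$, that $|\Delta|^2e^{-\varphi_0}dz=Z\,dm$, and that $|\db_jG|^2=|\nabla_jG|^2/4$. Hence there exists $u_\epsilon$ such that
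\[
\db u_\epsilon=\db(\Delta G),\qquad\int|u_\epsilon|^2e^{-\varphi_\epsilon}dz\le ZI .
\]
A weak limit point $u$ in $L^2_{\rm loc}$ solves the same equation and satisfies the same bound with $\varphi_0$.

Antisymmetrizing $u$ in the variables $z_j$, $j\in J$, preserves both properties. Then $\Delta G-u$ is entire and antisymmetric in these variables, so it is divisible by $z_i-z_j$ for $i,j\in J$. The function $h=G-u/\Delta$ has the required properties.
\end{proof}

\subsection{The Poincar\'e inequality with a pinned particle}

We use the coordinates $w_j=\sqrt n/s_j$, which send the origin to infinity. Under both $\mu^n$ and $\mu^n_0$, the density of $(w_j)$ is proportional to
\begin{equation}\label{:w}
|\Delta(w)|^\beta\prod_j(1+|w_j|^2)^{-a}.
\end{equation}
Indeed, in both cases the change of variables produces the power $2a-\beta(n-1)-4=0$ of $|w_j|$. The pinned particle has disappeared from the formula, and only the number of variables differs. We also have $\sum_j(1+|w_j|^2)^2|\nabla_{w_j}f|^2=n\Gamma_n(f)$.

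\begin{lemma}\label{l:22}
Let $\nu$ be $\mu^n$ or $\mu^n_0$. If $f$ is a bounded, smooth, real, symmetric function of $(w_j)$, then $\beta\Var_\nu(f)\le\int\Gamma_n(f)\,d\nu$. This applies in particular to $f\in\CC$.
\end{lemma}

\begin{proof}
We may assume $\int f\,d\nu=0$. Lemma \ref{l:21} gives an entire function $h$ of $(w_j)$ such that
\[
\|f-h\|^2_{L^2(\nu)}\le\frac n{4a}\int\Gamma_n(f)\,d\nu .
\]
Decompose $f=\sum_{k\in\mathbb Z}f_k$ orthogonally, where $f_k(e^{\mathrm i\theta}w)=e^{\mathrm ik\theta}f_k(w)$, and do the same for $h$. Then $h_k=0$ for $k<0$, and $h_0$ is constant. Furthermore, $f_{-k}=\bar f_k$, and $f_0$ has mean zero. Therefore, in $L^2(\nu)$,
\[
\|f-h\|^2\ge\|f_0\|^2+\sum_{k<0}\|f_k\|^2\ge\frac12\|f\|^2 .
\]
Because $2a\ge\beta n$, the claim follows.
\end{proof}

\subsection{Correlation functions and the force}

The use of subharmonicity in the next proof goes back to Lieb; see \cite{Th} for its application to correlation functions.

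\begin{lemma}\label{l:23}
For each $k$, the $k$-point correlation functions of $\mu^n$ and $\mu^n_0$ with respect to $\lambda_n$ are bounded uniformly in $n$.
\end{lemma}

\begin{proof}
Let $\ell=\sum_j\chi(s_j)^2$ and $m_k=\int\ell^kd\mu^n$. Then $m_1\le c$ and $\Gamma_n(\ell)\le c\ell$. Lemma \ref{l:22} for $\ell^k$ yields
\[
m_{2k}\le m_k^2+ck^2m_{2k-1}\le m_k^2+ck^2m_{2k}^{1-1/2k}.
\]
Taking $k=1,2,4,\dots$, we see that each $m_k$ is bounded uniformly in $n$.

Let $U(0)$ be the unit disc, and let $U(x)$ be the congruent spherical cap centered at $x$. Let $q$ be the density of $\mu^n$ with respect to $\lambda_n^{\otimes n}$. As a function of one variable $s$, it is the product of a subharmonic function and $(1+|s|^2/n)^{-\beta N/2}$. Hence
\[
q(x,\cdot)\le c\int_{U(x)}q(y,\cdot)\,\lambda_n(dy)
\]
for $x=0$, with $c$ independent of $n$. By invariance, this holds for all $x$. Apply it in $k$ variables and integrate over the others. The $k$-point function at $(x_1,\dots,x_k)$ is then at most
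\[
c^k\int\prod_{i=1}^k\sss(U(x_i))\,d\mu^n\le c^km_k .
\]
The $k$-point function of $\mu^n_0$ is $\pi$ times the $(k+1)$-point function of $\mu^n$ with one variable at the origin.
\end{proof}

In complex notation, the force on the pinned particle is $b^n=-\frac\beta2\sum_j1/\bar s_j$. Let
\[
\mathcal V=\sum_j\Big(\partial_j+\frac{\bar s_j^{\,2}}n\,\db_j\Big),\qquad\partial_j=\frac\partial{\partial s_j}.
\]

\begin{lemma}\label{l:24}
For $f\in\CC$, we have $\int\mathcal Vf\,d\mu^n_0=\int f\,\overline{b^n}\,d\mu^n_0$. Moreover,
\[
\int|b^n|^2d\mu^n_0=\frac{\beta N}{2n}.
\]
\end{lemma}

\begin{proof}
Let $p$ be the Lebesgue density of $\mu^n_0$. The pair terms cancel in $\sum_j\partial_j\log p$, and they contribute $\frac\beta2(N-1)\sum_j\bar s_j$ to $\sum_j\bar s_j^{\,2}\db_j\log p$. Hence
\[
\mathcal V\log p+\frac2n\sum_j\bar s_j=\frac\beta2\sum_j\frac1{s_j}+\Big(\frac{\beta N}2+2-a\Big)\frac1n\sum_j\bar s_j=-\overline{b^n}.
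\]
The first claim follows by integration by parts. There is no boundary term because
\[
p\le c(n)\prod_j(1\wedge|s_j|^\beta)(1+|s_j|^2)^{-2}
\]
and $p$ has a locally integrable gradient. The same computation applies with $b^n$ in place of $f$, since the flux through $\{|s_j|=\epsilon\}$ is $O(\epsilon^\beta)$. As $\mathcal Vb^n=\beta N/2n$, we obtain the second claim.
\end{proof}

Let $e_k(w)$ be the $k$th elementary symmetric polynomial in $w_1,\dots,w_N$. The bound on $p$ above shows that $e_k(w)\in L^2(\mu^n_0)$.

\begin{lemma}\label{l:25}
For each $k\ge1$, $\lim_{n\to\infty}n^{-k}\int|e_k(w)|\,d\mu^n_0=0$.
\end{lemma}

\begin{proof}
Let $A\ge1$ and $w'_j=\chi(w_j/A)w_j$. In the coordinate $w$, we have $\lambda_n=n(1+|w|^2)^{-2}dw$. Hence Lemma \ref{l:23} gives
\[
\int|e_k(w)-e_k(w')|\,d\mu^n_0\le c_kn^k/A .
\]
The sum $\sum_jw'_j$ has mean zero by rotation invariance. Its variance is bounded uniformly in $n$ by Lemma \ref{l:22}. Because $|w'_j|\le2A$, we have
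\[
k!\,|e_k(w')|\le(2An)^{k-1}\Big|\sum_jw'_j\Big|+c_kA^kn^{k-1}.
\]
Thus the upper limit in question is at most $c_k/A$. Let $A\to\infty$.
\end{proof}

\section{Coulomb random point fields and the sharp inequality}\label{s:3}

In Section \ref{s:3}, we prove Theorem \ref{t:2}.

\subsection{Passage to the limit}

By Lemma \ref{l:23}, $\{\mu^n\}$ and $\{\mu^n_0\}$ are tight. Let $\mu$ be a limit point of $\{\mu^n\}$. From now on, $n\to\infty$ along a subsequence such that $\mu^n\to\mu$ and $\mu^n_0$ converges, say to $\mu'$. By Lemma \ref{l:23}, expectations converge for every continuous function that is bounded by a polynomial in $\sss(K)$ for some compact $K$.

\begin{proposition}\label{p:31}
We have $\mu'=\mu_0$. The field $\mu$ satisfies \As{A1}--\As{A3} and \eqref{:b}. If $\beta=2$, then $\mu=\mug$.
\end{proposition}

\begin{proof}
The maps $\mathcal R^n_x$ and their inverses converge locally uniformly to translations. Hence $\mu$ is invariant under isometries. It has intensity $1/\pi$ and bounded correlation functions by Lemma \ref{l:23}. The reduced Palm measure of $\mu^n$ at $x$ is the image of $\mu^n_0$ under $\mathcal R^n_x$. Passing to the limit in Campbell's formula, we obtain $\mu'=\mu_0$.

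By Lemma \ref{l:22}, the variance of $\sum_j\chi(s_j/R)$ under $\mu$ is at most $(\pi\beta)^{-1}\int|\nabla\chi|^2ds$. Its mean tends to infinity with $R$. Thus the empty configuration has probability zero, and \As{A1} holds. Lemma \ref{l:22} for $\mu^n_0$ gives \As{A3}.

For real $f\in\CC$, there is a compact $K$ such that $\mathcal Vf=-\frac12\overline{Df}+O(\sss(K)/n)$. Hence Lemma \ref{l:24} yields
\begin{equation}\label{:31}
\int Df\,d\mu_0=-2\lim_n\int fb^n\,d\mu^n_0 .
\end{equation}
By rotation invariance, each real component of $b^n$ has second moment at most $\beta/4$. Therefore $|\int D_pf\,d\mu_0|\le\sqrt\beta\,\|f\|$, and the Riesz theorem gives \As{A2}.

Let $b^{(R)}$ be the expression under the limit in \eqref{:b}, including the factor $-\beta/2$. Then
\[
b^n-b^{(R)}=\sum_j\phi_R(s_j),\qquad\phi_R(s)=-\frac\beta2\,\frac{1-\chi(s/R)}{\bar s}.
\]
The function $\phi_R$ is smooth on the sphere, and the sum has mean zero under $\mu^n_0$. By Lemmas \ref{l:22} and \ref{l:23}, its second moment is at most $c\int|\nabla\phi_R|^2ds\le c/R^2$. Moreover, $\int fb^{(R)}d\mu^n_0\to\int fb^{(R)}d\mu_0$, because the intensities are bounded and $1/|s|$ is locally integrable. Together with \eqref{:31}, this gives
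\[
\Big|\int f\,(b-b^{(R)})\,d\mu_0\Big|\le c\|f\|/R\quad\text{for }f\in\CC .
\]
Hence $\|b-b^{(R)}\|\le c/R$, which proves \eqref{:b}.

For $\beta=2$, $\mu^n$ is determinantal with kernel
\[
\pi^{-1}(1+x\bar y/n)^{n-1}\{(1+|x|^2/n)(1+|y|^2/n)\}^{-(n+1)/2}.
\]
This converges locally uniformly to $\mathsf K$.
\end{proof}

\subsection{The sharp inequality}

\begin{proposition}\label{p:32}
The field $\mu$ satisfies \As{A4}.
\end{proposition}

\begin{proof}
Let $f\in\CC$ be real with $\int f\,d\mu_0=0$. The rotations about the origin preserve $\mu_0$, $\CC$, and $\EY$. The Fej\'er means of $f$ under these rotations converge to $f$ in $L^2(\mu_0)$ and do not increase $\EY$. We may therefore assume that $f$ has no angular modes of order greater than some $k_0$.

\smallskip\noindent\emph{Step 1: a test function of all the particles.}
Let $(z_0,\dots,z_N)$ be the points of $\mu^n$ divided by $\sqrt n$. Their law $m$ has the form in Lemma \ref{l:21}. Set
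\[
y_j=\frac{z_j-z_0}{1+\bar z_0z_j},\qquad w_j=\frac1{y_j}\quad(1\le j\le N),\qquad\kappa=\frac1{1+|z_0|^2}.
\]
The map $z_j\mapsto y_j$ is a rotation of the sphere that takes $z_0$ to the origin. Hence $z_0$ and $\sss=\sum_j\delta_{\sqrt n\,y_j}$ are independent under $m$, with laws $\lambda(dz_0)=\pi^{-1}\kappa^2dz_0$ and $\mu^n_0$. The $w_j$ are the coordinates of $\sss$ used in \eqref{:w}.

Fix a real $\tau\in C_0^\infty(\C)$ such that $\int\tau^2d\lambda=1$, and let
\[
G(z_0,\dots,z_N)=\tau(z_0)f(\sss).
\]
Then $G$ is bounded, smooth, and symmetric in $z_1,\dots,z_N$. Furthermore, $\int G^2dm\to\|f\|^2$. Because rotations are isometries,
\[
\sum_{j\ge1}(1+|z_j|^2)^2|\nabla_jG|^2=n\tau^2\,\Gamma_n(f).
\]
For the variable $z_0$, we compute
\[
\frac{\partial y_j}{\partial z_0}=-\kappa(1-\bar z_0y_j),\qquad\frac{\partial y_j}{\partial\bar z_0}=-\kappa y_j(y_j+z_0).
\]
Let $K$ be a compact set on which $f$ depends. Only the points with $\sqrt n\,y_j\in K$ contribute to $\nabla_0G$, and for them $y_j=O(n^{-1/2})$. Thus
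\[
(1+|z_0|^2)\nabla_0G=\sqrt n\,\tau\,Df+O(1+\sss(K)).
\]
Consequently,
\[
\frac1n\int\sum_{j\ge0}(1+|z_j|^2)^2|\nabla_jG|^2dm\to2\EY(f,f).
\]
Let $h=h^n$ be given by Lemma \ref{l:21} with $J=\{1,\dots,N\}$. Since $n/4a\to1/2\beta$, we have
\begin{equation}\label{:32}
\limsup_n\int|G-h|^2dm\le\frac1\beta\,\EY(f,f).
\end{equation}

\smallskip\noindent\emph{Step 2: the structure of $h$.}
We have $h=Q/\prod_{j\ge1}(z_j-z_0)$, where $Q$ is entire and symmetric in $z_1,\dots,z_N$. As $z_j\to\infty$ with the other variables fixed, the density of $m$ is of exact order $|z_j|^{-4}$. Because $h\in L^2(m)$, $Q$ has degree at most one in each $z_j$, $j\ge1$. Hence there exist entire functions $c_l$ such that
\[
h=\sum_{l=0}^Nc_l(z_0)\,e_l(u_1,\dots,u_N),\qquad u_j=\frac1{z_j-z_0}.
\]
Note that $u_j=t+\kappa w_j$, where $t=t(z_0)=-\kappa\bar z_0$. Hence
\[
e_l(u)=\sum_{k=0}^l\binom{N-k}{l-k}t^{l-k}\kappa^ke_k(w).
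\]
Let $p(z_0,t)=\sum_l\binom Nlc_l(z_0)t^l$ and $N^{[k]}=N(N-1)\cdots(N-k+1)$. Then
\[
h=\sum_{k=0}^N\frac{\kappa^k}{N^{[k]}}\,(\partial_t^kp)(z_0,t(z_0))\,e_k(w).
\]
Set $H(z_0)=p(z_0,t(z_0))$. The function $p$ is holomorphic in both variables, and $\partial t/\partial\bar z_0=-\kappa^2$. We thus obtain
\begin{equation}\label{:33}
h=\sum_{k=0}^N\frac{\kappa^k}{N^{[k]}}\,\big\{(-\kappa^{-2}\db)^kH\big\}(z_0)\,e_k(w).
\end{equation}
For $k\ge1$, $e_k(w)$ has mean zero under $\mu^n_0$ by rotation invariance. Hence $H$ is the conditional expectation of $h$ given $z_0$, and $\|H\|_{L^2(\lambda)}\le\|h\|_{L^2(m)}$.

\smallskip\noindent\emph{Step 3: $G$ is almost orthogonal to $h$.}
Integrating by parts $k$ times, we find $\tau_k\in C_0^\infty(\C)$, depending only on $\tau$ and $k$, such that
\[
\int\tau\kappa^k(-\kappa^{-2}\db)^kH\,d\lambda=\int\tau_kH\,d\lambda .
\]
Moreover, $\int fe_k(w)\,d\mu^n_0=0$ for $k>k_0$. Hence \eqref{:33} gives
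\[
\Big|\int Gh\,dm\Big|\le\epsilon_n\|h\|_{L^2(m)},\qquad\epsilon_n=\sum_{k=0}^{k_0}\frac{\|\tau_k\|_{L^2(\lambda)}}{N^{[k]}}\Big|\int fe_k(w)\,d\mu^n_0\Big| .
\]
The term with $k=0$ tends to zero because $\int f\,d\mu_0=0$. The others tend to zero by Lemma \ref{l:25}. Therefore
\[
\int|G-h|^2dm\ge\int G^2dm-\epsilon_n^2\to\|f\|^2 .
\]
Combining this with \eqref{:32}, we conclude that $\beta\|f\|^2\le\EY(f,f)$.
\end{proof}

Theorem \ref{t:2} follows from Propositions \ref{p:31} and \ref{p:32}.

\section{Tagged particle and environment processes}\label{s:4}

In Sections \ref{s:4} and \ref{s:5}, we assume \As{A1}--\As{A4}.

\subsection{The processes and their martingales}

We rely on \cite[Lemma 2.1 and Theorems 2.5--2.7]{O10}. The hypotheses there are that $\mu$ is translation invariant with locally bounded correlation functions, that the unlabeled and one-labeled forms are closable, and that the set of empty or non-simple configurations has zero capacity. They are known for $\mug$, and we check them in general in Section \ref{s:6}.

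The conclusions are as follows. The closure of $\int\DD[f,f]\,d\mu$ is associated with a diffusion in which particles neither collide nor explode. For each tagged particle, $\YY$ is the diffusion associated with $(\EY,\dY)$. The pair $(X,\YY)$ is the diffusion associated with the closure of
\[
\EXY(g,g)=\int\Big\{\frac12|\hat\nabla g|^2+\DD[g,g]\Big\}\,dx\,d\mu_0,\qquad\hat\nabla=\nabla_x+D,
\]
on $L^2(dx\times\mu_0)$. Both forms are quasi-regular. For $\mu=\mug$, the labeled process is the solution of \eqref{:ISDE} constructed in \cite{O12}. We write $S_t$ for the semigroup of $(X,\YY)$. It commutes with the translations in $x$.

By Lemma \ref{l:61}, $\CC$ and $C_0^\infty\otimes\CC$ are cores of these two forms. Hence $D$, $\DD$, \As{A2}--\As{A4}, and \eqref{:key} extend to $\dY$. By \As{A2}, $b$ has mean zero. It is unique, and hence covariant under the linear isometries of $\R^2$.

\begin{lemma}\label{l:41}
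Equation \eqref{:X} holds with a standard Brownian motion $B$. For $g\in L^2(dx\times\mu_0)$, the process $M_u=S_{t-u}g(X_u,\YY_u)$, $u\le t$, is a martingale such that
\[
d\langle M,B\rangle_u=\hat\nabla S_{t-u}g(X_u,\YY_u)\,du .
\]
The same holds for $T_{t-u}f(\YY_u)$, $f\in L^2(\mu_0)$, with $D$ in place of $\hat\nabla$.
\end{lemma}

\begin{proof}
We use Fukushima's decomposition \cite[Chapter 5]{FOT}, \cite{CF}. The functions $x_p$ and $1\otimes f$, $f\in\dY$, belong locally to the domain of $\EXY$. The martingale parts of two functions $g$ and $g'$ have bracket
\[
\int_0^t\{\hat\nabla g\cdot\hat\nabla g'+2\DD[g,g']\}(X_u,\YY_u)\,du .
\]
Hence the martingale part $B$ of $X$ is a standard Brownian motion. For $g\in C_0^\infty\otimes\CC$, \As{A2} gives
\[
\EXY(x_p,g)=\frac12\int\hat\nabla_pg\,dx\,d\mu_0=-\int b_pg\,dx\,d\mu_0 .
\]
Thus the part of zero energy is $\int_0^tb(\YY_u)\,du$.

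If $g$ is in the domain of the generator, then $u\mapsto S_{t-u}g$ is continuous in the form norm and continuously differentiable in $L^2$. The formula for $\langle M,B\rangle$ follows by freezing $u$ on the intervals of a fine partition. It extends to all $g$ because $\int_0^t\|\hat\nabla S_ug\|^2du\le\|g\|^2$ in $L^2(dx\times\mu_0)$. The argument for $T_t$ is the same.
\end{proof}

\subsection{Twisted semigroups}

For $F\in\R^2$ and $\theta\in\C^2$, we define a form on the complexification of $\dY$ by
\[
\mathscr A_{F,\theta}(u,v)=\int\Big\{\frac12(D+\theta)u\cdot(D-\theta)\bar v+\DD[u,\bar v]-\{F\cdot(D+\theta)u\}\bar v\Big\}\,d\mu_0 .
\]
The dot product is bilinear. The difference $\mathscr A_{F,\theta}-\EY$ is polynomial in $\theta$ and has relative form bound zero. Hence these forms are closed and sectorial with a common domain. The associated semigroups $T^{F,\theta}_t$ are entire in $\theta$ in the operator norm \cite[Theorems VII.4.2 and IX.2.6]{Ka}. We write $T^F_t=T^{F,0}_t$.

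\begin{lemma}\label{l:42}
For $u\in L^2(\mu_0)$, we have $T^F_tu(\sss)=E^F_\sss[u(\YY_t)]$ for $\mu_0$-a.e.\ $\sss$. For all $\theta\in\C^2$,
\begin{equation}\label{:FK}
E^F[e^{\theta\cdot X_t}]=(T^{F,\theta}_t1,1).
\end{equation}
\end{lemma}

\begin{proof}
Let $S^F_tg(x,\sss)=E_\sss[Z_t\,g(x+X_t,\YY_t)]$. By the Schwarz inequality, $S^F_t$ has norm at most $e^{|F|^2t/2}$ on $L^2(dx\times\mu_0)$. From $dZ=ZF\cdot dB$ and Lemma \ref{l:41}, we have
\[
S^F_tg=S_tg+\int_0^tS^F_u\,(F\cdot\hat\nabla S_{t-u}g)\,du .
\]
The semigroup of the form $\EXY(g,g')-\int(F\cdot\hat\nabla g)\,\overline{g'}\,dx\,d\mu_0$ satisfies the same Duhamel identity. The operator $\hat\nabla S_r$ has norm at most $r^{-1/2}$, so Gronwall's lemma shows that the two semigroups coincide.

The Fourier transform in $x$ decomposes this form into the direct integral of the forms $\mathscr A_{F,\mathrm i\xi}$. It turns $S^F_t$ into the operators $u\mapsto E^F_\cdot[e^{\mathrm i\xi\cdot X_t}u(\YY_t)]$. These operators therefore equal $T^{F,\mathrm i\xi}_t$ for a.e.\ $\xi$, and for all $\xi$ by continuity. Taking $\xi=0$ gives the first claim. The characteristic function of $X_t$ thus extends to an entire function. Hence $X_t$ has all exponential moments, and \eqref{:FK} follows.
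\end{proof}

\begin{lemma}\label{l:43}
For $\theta\in\R^2\cup\mathrm i\R^2$ and complex $u\in\dY$,
\[
\frac12\|(D+\theta)u\|^2+\int\DD[u,\bar u]\,d\mu_0\ge\frac{\beta|\theta|^2}{4\beta+2|\theta|^2}\,\|u\|^2 .
\]
\end{lemma}

\begin{proof}
Let $q$ be the left-hand side. We may assume $\theta=\zeta e$, where $e\in\R^2$ is a unit vector and $\zeta\ne0$. By \eqref{:key},
\[
|\zeta|\Big|\int u\,d\mu_0\Big|\le\|e\cdot Du+\zeta u\|+\Big|\int e\cdot Du\,d\mu_0\Big|\le2\sqrt q .
\]
By \As{A3}, $\Var(u)\le2q/\beta$. Hence $\|u\|^2\le(4|\theta|^{-2}+2/\beta)\,q$.
\end{proof}

\section{Proof of the main theorems}\label{s:5}

In Section \ref{s:5}, we prove Theorems \ref{t:3}--\ref{t:5} and then Theorem \ref{t:1}.

\subsection{Proof of Theorem \ref{t:3}}

Claim (1) is \As{A4} on $\dY$. Because $b_1$ has mean zero and $\|b_1\|^2\le\beta/4$, it gives the bounds on $C(t)$. Hence $0\le2\int_0^\infty C(t)\,dt\le1/2$.

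For $u\le t$, Lemma \ref{l:41} and \As{A2} yield
\[
E[B_{1,t}\,b_1(\YY_u)]=\int_0^u\!\!\int D_1T_{u-r}b_1\,d\mu_0\,dr=-2\int_0^uC(r)\,dr .
\]
Squaring \eqref{:X}, we obtain
\[
E[X_{1,t}^2]=t-2\int_0^t(t-u)C(u)\,du=\sigma^2t+2\int_0^\infty(u\wedge t)\,C(u)\,du .
\]
The last term lies between $0$ and $1/2\beta$. This proves (2).

Let $\psi=(-L)^{-1}b$, which exists by (1). We use a quasi-continuous version. Then
\[
X_t=M_t+\psi(\YY_0)-\psi(\YY_t),
\]
where $M$ is a continuous $L^2$-martingale with stationary increments. By (2) and isotropy, $M_t$ has covariance $\sigma^2t$ times the identity. The process $\YY$ is ergodic by (1). Hence $\langle M_p,M_q\rangle_t/t\to\sigma^2\delta_{p,q}$ $P$-a.s.

Doob's inequality shows that $\sup_{t\le1}|\psi(\YY_t)|\in L^2(P)$. By stationarity and the Borel--Cantelli lemma, $\psi(\YY_t)/\sqrt t\to0$ $P$-a.s. Both limits hold $P_\sss$-a.s.\ for $\mu_0$-a.e.\ $\sss$. The martingale central limit theorem gives the invariance principle under each such $P_\sss$. By Campbell's formula, for $\mu$-a.e.\ configuration every particle sees such an $\sss$. This proves (3). \qed

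\subsection{Proof of Theorem \ref{t:4}}

Let $\mathscr H$ be the space of real functions of mean zero in $\dY$. By \As{A4}, it is a Hilbert space under $\EY$. For $u\in\mathscr H$, \As{A3} gives
\[
|(F\cdot Du,u)|\le\frac{|F|}{\sqrt\beta}\,\|Du\|\Big(2\int\DD[u,u]\,d\mu_0\Big)^{1/2}\le\frac{|F|}{\sqrt\beta}\,\EY(u,u).
\]
For $|F|<\sqrt\beta$, this and \As{A4} imply
\begin{equation}\label{:coer}
\mathscr A_{F,0}(u,u)\ge\Big(1-\frac{|F|}{\sqrt\beta}\Big)\EY(u,u)\ge\gamma_F\|u\|^2 .
\end{equation}

Define a bounded operator $K_F$ on $\mathscr H$ by $\EY(v,K_Fu)=(F\cdot Dv,u)$. It is linear in $F$. By \eqref{:coer} and the Lax--Milgram lemma, $1-K_F$ is invertible. We set
\begin{equation}\label{:h}
h_F=1-2(1-K_F)^{-1}(F\cdot\psi).
\end{equation}
By \As{A2}, $\int F\cdot Dv\,d\mu_0=-2\EY(v,F\cdot\psi)$. Hence $\mathscr A_{F,0}(v,h_F)=0$ for all $v\in\dY$, that is, $(T^F_t)^*h_F=h_F$.

Because $T^F_t1=1$, the adjoint $(T^F_t)^*$ preserves the functions of mean zero. By \eqref{:coer}, it has norm at most $e^{-\gamma_Ft}$ on them. As $g_t=(T^F_t)^*g$, we obtain the estimate in (1). Taking $g=1$ shows that $h_F\ge0$. By approximation, $g_t\to h_F$ in $L^1(\mu_0)$ for every probability density $g$. Thus $h_F\mu_0$ is the unique absolutely continuous invariant probability measure, and it is ergodic.

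Let $A=\{h_F=0\}$. Invariance gives $T^F_t1_A=0$ a.e.\ on $A^c$. The laws $P^F_\sss$ and $P_\sss$ are equivalent up to time $t$, so $(T_t1_A,1_{A^c})=0$. Letting $t\to\infty$, we obtain $\mu_0(A)=0$. This proves (1).

Under $P^F$, the process $B_t-Ft$ is a Brownian motion. Since $bh_F\in L^1(\mu_0)$ and $h_F>0$, the ergodic theorem and \eqref{:X} give
\[
\frac{X_t}t\to v(F)=F+\int bh_F\,d\mu_0\quad P^F\text{-a.s.}
\]
By \eqref{:h}, $v$ is real analytic, and $v(F)=F-2\int b\,(F\cdot\psi)\,d\mu_0+O(|F|^2)$. Isotropy gives $2(b_p,\psi_q)=(1-\sigma^2)\delta_{p,q}$ and $v(-F)=-v(F)$. This proves (2).

Now let $F\ne0$ be arbitrary, and let $\rho=\beta|F|^2/(4\beta+2|F|^2)$. Expanding the definition, we find
\[
\mathscr A_{F,-F}(u,u)=\frac12\|(D-F)u\|^2+\int\DD[u,\bar u]\,d\mu_0 .
\]
Hence $E^F[e^{-F\cdot X_t}]\le e^{-\rho t}$ by Lemmas \ref{l:42} and \ref{l:43}. Chebyshev's inequality and the Borel--Cantelli lemma give (3) along integer times.

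To fill in the other times, note that $\operatorname{Re}\mathscr A_{0,\theta}(u,u)\ge-|\theta|^2\|u\|^2/2$ for $\theta\in\R^2$. Hence $E[e^{\theta\cdot X_t}]\le e^{|\theta|^2t/2}$. The increments of $X$ are stationary under $P$, so chaining gives
\[
P\Big(\sup_{k\le t\le k+1}|X_t-X_k|>r\Big)\le ce^{-r^2/c}.
\]
By the Schwarz inequality, the $P^F$-probability of the same event is at most $ce^{|F|^2(k+1)/2-r^2/2c}$. For $r=\epsilon k$, this is summable in $k$. This proves (3). \qed

\subsection{Proof of Theorem \ref{t:5}}

Let $\Pi u=(u,h_F)1$. By Theorem \ref{t:4}(1), $T^F_t-\Pi$ has norm $O(e^{-\gamma_Ft})$. Thus $1$ is a simple eigenvalue of $T^F_1$, and the rest of the spectrum lies in $\{|\zeta|\le e^{-\gamma_F}\}$.

We apply analytic perturbation theory \cite[Chapter VII]{Ka}. For small $\theta$, the generator of $T^{F,\theta}_t$ has a simple eigenvalue $\Lambda_F(\theta)$ near $0$, with eigenprojection $\Pi(\theta)$. Both are holomorphic in $\theta$. The rest of the spectrum of $T^{F,\theta}_1$ lies inside the circle $\{|\zeta|=e^{-\delta}\}$, on which the resolvent is uniformly bounded. Hence
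\[
T^{F,\theta}_t=e^{t\Lambda_F(\theta)}\Pi(\theta)+O(e^{-\delta t}).
\]
By \eqref{:FK}, the expansion in (1) holds with $c_F(\theta)=(\Pi(\theta)1,1)$. The statement on cumulants follows by taking logarithms in a smaller neighborhood and using Cauchy's estimates.

Let $F=0$ and $\phi_t(\xi)=E[e^{\mathrm i\xi X_{1,t}}]$. The law of $X_t$ is symmetric, so $\Lambda_0$ and $c_0$ are even. By Theorem \ref{t:3}(2), $\partial_1^2\Lambda_0(0)=\sigma^2$. The error term in (1) is holomorphic and vanishes at $\theta=0$. Hence there exists $\epsilon>0$ such that, for $|\xi|\le\epsilon$,
\[
|\phi_t(\xi)-e^{-\sigma^2t\xi^2/2}|\le c(\xi^2+t\xi^4)e^{-\sigma^2t\xi^2/4}+c|\xi|e^{-\delta t}.
\]
The form $\mathscr A_{0,(\mathrm i\xi,0)}$ is the left-hand side in Lemma \ref{l:43}. Hence $|\phi_t(\xi)|\le e^{-t/c}$ for $|\xi|\ge\epsilon$. By Esseen's smoothing inequality, the supremum in (2) is at most
\[
c\int_{|\xi|\le\sqrt t}\frac{|\phi_t(\xi)-e^{-\sigma^2t\xi^2/2}|}{|\xi|}\,d\xi+\frac ct ,
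\]
which is $O(1/t)$. \qed

\subsection{Proof of Theorem \ref{t:1}}

By Theorem \ref{t:2} and Lemma \ref{l:61}, the infimum is at least $2$. For the converse, we use long density waves, as in \cite{Su}. Let $\phi\in C_0^\infty(\C\setminus\{0\})$ be real and non-zero, and let $f_R=\sum_j\phi(s_j/R)$.

The measure $\mu_0$ is determinantal with kernel $\mathsf K(x,y)-\pi^{-1}e^{-(|x|^2+|y|^2)/2}$. On the support of $\phi(\cdot/R)$, this differs from $\mathsf K$ by $O(e^{-R^2/c})$. Hence, as $R\to\infty$,
\begin{align*}
\Var(f_R)&=\frac1{2\pi^2}\iint\Big|\phi\Big(\frac xR\Big)-\phi\Big(\frac yR\Big)\Big|^2e^{-|x-y|^2}dx\,dy+o(1)\to\frac1{4\pi}\int|\nabla\phi|^2dx,\\
\int\DD[f_R,f_R]\,d\mu_0&\to\frac1{2\pi}\int|\nabla\phi|^2dx .
\end{align*}
Finally, $Df_R=-R^{-1}\sum_j(\nabla\phi)(s_j/R)$ has mean $o(1)$, and its variance is $O(R^{-2})$ by the first formula. Thus $\EY(f_R,f_R)/\Var(f_R)\to2$. \qed

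\section{Appendix: cores, closability, and capacity}\label{s:6}

In Section \ref{s:6}, we assume \As{A1} and \As{A2}, and check the hypotheses of \cite{O10} by standard arguments. Let $\mu^{[k]}$ be the $k$th reduced Campbell measure, with $\mu^{[0]}=\mu$. The one-labeled form is
\[
\int\Big\{\frac12|\nabla_xg|^2+\DD[g,g]\Big\}\,d\mu^{[1]}.
\]
In \cite{O10}, each form is first defined on the functions of finite norm and energy that are local and smooth, or are finite sums of products of such functions with elements of $C_0^\infty(\R^2)$.

Let $\eta$ be smooth and decreasing, with $\eta=1$ on $(-\infty,1/2]$ and $\eta=0$ on $[1,\infty)$. We set
\[
\eta_{R,M}(\sss)=\eta\Big(\frac1M\sum_j\chi(s_j/R)^2\Big).
\]
Then $\eta_{R,M}$ vanishes if the disc of radius $R$ contains $M$ or more points. Furthermore,
\begin{equation}\label{:eta}
\DD[\eta_{R,M},\eta_{R,M}]\le\frac c{MR^2},\qquad|D\eta_{R,M}|\le\frac c{MR}\,\sss(\{|s|\le2R\}).
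\end{equation}

\begin{lemma}\label{l:61}
For the unlabeled form and $\EY$, $\CC$ is dense in the initial domain with respect to the form norm. For the one-labeled form and $\EXY$, the same holds for $C_0^\infty\otimes\CC$.
\end{lemma}

\begin{proof}
If a local smooth $f$ depends only on the disc of radius $R-1$, then $f\eta_{R,M}\in\CC$. By the first bound in \eqref{:eta}, multiplying by $\eta_{R,M}$ and letting $M\to\infty$ proves the claim for the unlabeled and one-labeled forms. For $\EY$, we first make $f$ bounded by a smooth truncation, and then use both bounds in \eqref{:eta}.

For $\EXY$, write $g=\sum_i\phi_i\otimes f_i$ with orthonormal $\phi_i$. Then $f_i=\int\phi_ig\,dx$ has finite norm and finite $\EY$-energy. Thus the claim reduces to that for $\EY$.
\end{proof}

\begin{lemma}\label{l:62}
The unlabeled and one-labeled forms are closable. The set of empty or non-simple configurations has zero capacity.
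\end{lemma}

\begin{proof}
Let $G(y,\sss)$ be smooth, local in $\sss$, and compactly supported in $y$. Suppose that $G$ and its first derivatives are bounded. Apply \As{A2} to $G(y,\vartheta_{-y}\,\cdot)$ and integrate in $y$. We obtain
\begin{equation}\label{:ibp}
\int\nabla_yG\,d\mu^{[1]}=-2\int b(\vartheta_y\sss)\,G(y,\sss)\,d\mu^{[1]}.
\end{equation}

Let $k\in\{0,1\}$, and let $g$ belong to the corresponding class in Lemma \ref{l:61}. The gradient of $g$ with respect to an unlabeled particle $y$ is an element $\nabla_yg$ of $L^2(\mu^{[k+1]})$. Let $H$ be the product of $\eta_{R,M}$, an element of $\CC$, and smooth functions of the $k+1$ marked points supported in the disc of radius $R$. On the support of $H$, the marked points can be chosen in boundedly many ways. Apply \eqref{:ibp} to $gH$, summed over the labeled point if $k=1$. The Schwarz inequality and $b\in L^2(\mu_0)$ then give
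\[
\Big|\int(\nabla_yg)H\,d\mu^{[k+1]}\Big|\le c_H\|g\|_{L^2(\mu^{[k]})}.
\]
For $k=1$, \eqref{:ibp} gives the analogous bound for $\nabla_xg$ directly. Such functions $H$ span a dense subspace. Hence, if $g_n\to0$ in $L^2$ and the gradients converge, then their limit is zero. This proves closability.

The function $\eta_{R,1}$ equals one near the empty configuration. Its norm and energy tend to zero as $R\to\infty$, by \As{A1} and \eqref{:eta}.

Finally, points have zero capacity in $\R^2$. We can thus choose $\omega_\epsilon\in C_0^\infty(\{|x|<1\})$ such that $\omega_\epsilon\ge0$, $\omega_\epsilon(0)=1$, and $\omega_\epsilon\to0$ in $H^1(\R^2)$. The function
\[
\sum_{i\ne j}\chi(s_i/R)\chi(s_j/R)\,\omega_\epsilon(s_i-s_j)
\]
exceeds one on a neighborhood of the configurations with a multiple point in the disc of radius $R$. Its norm and energy tend to zero as $\epsilon\to0$, because the correlation functions up to order four are bounded. This completes the proof.
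\end{proof}

\end{document}
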